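\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}

\title{Sharp singularity and corank asymptotics\\ for random combinatorial matrices of every density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Q$ be an $n\times n$ matrix whose rows are independent uniformly random zero-one vectors with exactly $d\le n/2$ ones. Ferber, Kwan and Sauermann proved that $Q$ is singular with probability $o(1)$ if $d\ge(1+\eps)\log n$. We determine the singularity probability up to a factor $1+o(1)$ for every $d$. More generally, for each fixed $r$, the probability that $Q$ has corank at least $r$ is asymptotic to the probability that it has at least $r$ zero columns or at most $n-r$ distinct rows. The proof is self-contained and works modulo powers of $3$.
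\end{abstract}

\section{Introduction}

Let $\Omega$ be the set of vectors in $\{0,1\}^n$ with exactly $d$ ones. Let $Q$ be the $n\times n$ matrix whose rows $R_1,\dots,R_n$ are independent and uniform on $\Omega$. For $0<d<n$, the matrices $Q$ and $\one\one^T-Q$ have the same column space, so we always assume $1\le d\le n/2$. Corank is taken over $\mathbb Q$, and logarithms are natural. Let $z$ be the number of zero columns of $Q$, and put
\[
p=\frac dn,\qquad N=\binom nd,\qquad \mu=n(1-p)^n,\qquad \lambda=\binom n2\frac1N .
\]
Thus $\mu=\E z$, and $\lambda$ is the expected number of pairs of equal rows.

\paragraph{Previous results.}
Nguyen \cite{Ng} proved that $\Pr(Q\text{ is singular})=O(n^{-C})$ for every $C$ when $d=n/2$. After an improvement in \cite{FJLS}, Tran \cite{Tr} obtained an exponential bound in the dense case. Jain, Sah and Sawhney \cite{JSS} found the exponential rate $(1/2+o(1))^n$ for $d=\lfloor n/2\rfloor$.

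In the sparse case, Ferber, Kwan and Sauermann \cite{FKS} proved the bound $o(1)$ for $d\ge(1+\eps)\log n$, as conjectured by Aigner-Horev and Person \cite{AP}. Li, Litvak and Yu \cite{LLY} recently proved a least singular value estimate that gives the bound $O(d^{-1/2})$ for $d\ge C\log n$. In \cite[Section 8]{LLY} they raise the analogue for $Q$ of the Bernoulli singularity conjecture: zero columns and identical rows or columns should account for the singularity probability.

For independent Bernoulli entries, Tikhomirov \cite{Ti} found the exponential rate. First-order asymptotics are known in the sparse case \cite{BR,LT,Hu}, for fixed $p<1/2$ \cite{JSS}, and for $p=1/2$ by recent work of Hu, Song and Wu \cite{HSW}. Huang \cite{Hu} also treats fixed corank in the sparse case. These results do not transfer to $Q$ by conditioning, since all row sums equal $d$ only with probability $e^{-\Theta(n\log(d+1))}$.

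\paragraph{New results.}
Let $\cT_r$ be the event that $z\ge r$ or $Q$ has at most $n-r$ distinct rows. Clearly $\cT_r$ implies $\corank Q\ge r$.

\begin{theorem}\label{main}
Fix an integer $r\ge1$. As $n\to\infty$, uniformly in $1\le d\le n/2$,
\[
\Pr(\corank Q\ge r)=(1+o(1))\Pr(\cT_r).
\]
If $d-\log n\to\infty$, then
\begin{equation}\label{explicit}
\Pr(\corank Q\ge r)=\frac{1+o(1)}{r!}\Big(e^{-\binom r2\frac p{1-p}}\mu^r+\lambda^r\Big),
\end{equation}
and in particular
\[
\Pr(Q\text{ is singular})=(1+o(1))\left[n\Big(1-\frac dn\Big)^n+\binom n2\binom nd^{-1}\right].
\]
\end{theorem}

\begin{theorem}\label{window}
Fix $\eps>0$. If $(\frac12+\eps)\log n\le d\le n/2$, then $\corank Q=z$ with probability $1-o(1)$. If $d-\log n\to c\in\mathbb R$ along a sequence of values of $n$, then $\corank Q$ converges in distribution to a Poisson variable of mean $e^{-c}$.
\end{theorem}

The case $r=1$ of Theorem~\ref{main} proves the conjectured description of singularity at every density. For $d=n/2$, it sharpens $(1/2+o(1))^n$ to $(\sqrt{\pi/8}+o(1))\,n^{5/2}2^{-n}$. For $C\log n\le d=o(\sqrt n)$, it replaces $O(d^{-1/2})$ by $(1+o(1))ne^{-d}$. The dominant cause of singularity changes from a zero column to a repeated row at $d=\frac n2-\frac34\log n+O(1)$. It also follows that $Q$ is nonsingular with probability $1-o(1)$ exactly when $d-\log n\to\infty$, as anticipated in \cite{FKS}.

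\paragraph{Method and credit.}
We follow an integer vector $w$ through the moduli $q=3,9,27,\dots$, and stop at the first $q$ for which its inner product with a random row has an atom larger than $3/q$. At that modulus all atoms are still at most $9/q$. A union bound then succeeds, provided such vectors form a superexponentially small proportion of $(\Z/q\Z)^n$.

This is a $3$-adic form of Tikhomirov's threshold and inversion of randomness argument \cite{Ti}, and it needs no nets or rounding. Using a Fourier moment of growing order to reach the scale $n^{1+\eps}/N$ is an idea of Hu, Song and Wu \cite{HSW}, who work over the reals with independent entries. Claim~1 below has a counterpart in their subspace count. We estimate the moment through the rank over $\F_3$ of a matrix with $o(n)$ rows, which allows both sparsity and fixed row sums. Reduction modulo a small prime and the tools (T1) and (T2) are used as in \cite{FKS}. The averaging in Lemma~\ref{average} follows \cite{RV,FKS}.

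\section{Conventions and tools}

We work along an arbitrary sequence of pairs $(n,d)$ with $n\to\infty$, and assume that $n$ is large. To prove the theorems we may pass to subsequences. A quantity is \emph{negligible} if it is $O(e^{-Cn})$ for every fixed $C$. We write $\Z_q=\Z/q\Z$ and $e(x)=\exp(2\pi ix)$, and $\|x\|$ is the distance from $x$ to $\Z$. The letter $R$ denotes a uniform element of $\Omega$. The weight of a zero-one vector is its number of ones. The support of a subspace is the union of the supports of its vectors. For a matrix $X$, we write $X_T$ for its restriction to the rows in $T$, and $X^J$ for its restriction to the columns in $J$.

\begin{itemize}
\item[(T1)] We can generate $R$ by choosing $d$ disjoint pairs of coordinates at random, one after another, and then using independent fair coins to put a one at one element of each pair.

\item[(T2)] Let $d\ge49$ and $1\le d'\le\min(d,n'-1)$. The law of a uniform vector of weight $d'$ in $\{0,1\}^{n'}$ is pointwise at most $d$ times the law of $n'$ independent Bernoulli$(d'/n')$ variables. Indeed, $d'$ is the mode of the corresponding binomial law, so by Chebyshev's inequality it has probability at least $3/(20\sqrt d)\ge1/d$.

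\item[(T3)] For an integer matrix $X$ with $h$ rows, put $\nu(X)=h-\rank_{\F_3}X$. Deleting rows cannot increase $\nu$. If $q$ is a power of $3$, then at most $q^{\nu(X)}$ row vectors $\xi\in\Z_q^h$ satisfy $\xi X=0$. This holds because a square submatrix that is invertible modulo $3$ is invertible modulo $q$.

\item[(T4)] If $V$ is a subspace of $\mathbb Q^n$, then the reduction of $V\cap\Z^n$ modulo $3$ has dimension $\dim V$. Indeed, the kernel of the reduction map is $3(V\cap\Z^n)$.

\item[(T5)] If $\beta$ is Bernoulli$(p)$ with $1/3\le p\le1/2$, then $|\E e(\pm\beta/3)|=(1-3p(1-p))^{1/2}\le3^{-1/2}$. We put $\theta=(1+2\cdot3^{-3/2})/3<0.462$.
\end{itemize}

\section{Anticoncentration of spread vectors}

Call $w$ \emph{$\delta$-spread} if no residue class modulo $3$ contains more than $(1-\delta)n$ of its coordinates. Call $q_*=q_*(n)$ \emph{admissible} if, for some fixed $K>0$ and $0<\eps\le1/2$, one of the following holds:
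\[
\text{(A)}\quad q_*=\min(e^{Kd},Ne^{-\eps d});
\qquad\qquad
\text{(B)}\quad d\ge n/3\ \text{ and }\ q_*=N/n^{1+\eps}.
\]
In both cases $1\le q_*\le2^n$. Throughout this section and the next, $d\to\infty$ and $q_*$ is admissible.

\begin{proposition}\label{key}
Fix $0<\delta<1/2$ and $r\ge1$. Except with negligible probability over $R_1,\dots,R_{n-r}$, every $\delta$-spread $w\in\Z^n$ with $R_1\cdot w=\dots=R_{n-r}\cdot w$ satisfies
\[
\max_b\Pr\nolimits_R(R\cdot w=b)\le9/q_*.
\]
\end{proposition}

Let $k$ be an even integer with $k\sim n/\sqrt{\log d}$, so that $k=o(n)$. Let $q_0$ be the largest power of $3$ not exceeding $d^{1/4}$. Let $X$ be a $k\times n$ matrix with independent rows uniform on $\Omega$. For a power $q$ of $3$ with $q_0<q\le q_*$, put
\[
H=\{a\in\Z_q:q_0a\ne0\},\qquad Y=|\{\xi\in H^k:\xi X=0\}|.
\]
The following lemma is proved in Section~\ref{secmoment}.

\begin{lemma}\label{moment}
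$\E Y$ is negligible, uniformly in $q$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{key}]
For a power $q$ of $3$, let $\rho_q(w)=\max_b\Pr(R\cdot w\equiv b\bmod q)$. This depends only on $w$ modulo $q$. We first show that every $\delta$-spread $w$ satisfies
\begin{equation}\label{low}
\rho_q(w)\le2/q\qquad\text{for }q\le q_0.
\end{equation}
Use (T1), and call a pair $(i,j)$ good if $w_i\not\equiv w_j\pmod3$. The first $m=\lfloor\delta d/2\rfloor$ pairs use at most $\delta n/2$ coordinates. Hence each of them is good with probability at least $\delta/2$, given the earlier pairs. For a good pair and $0\ne a\in\Z_q$, we have $|\cos(\pi a(w_i-w_j)/q)|\le\cos(\pi/q)\le1-q_0^{-2}$. Averaging over the coins and then over the pairs gives
\[
|\E e(aR\cdot w/q)|\le\big(1-\delta/(2q_0^2)\big)^m\le e^{-\Omega(\sqrt d)}.
\]
Fourier inversion now gives \eqref{low}.

For $q_0<q\le q_*$, let $\mathcal B_q$ be the set of $\delta$-spread $w\in\Z_q^n$ with $3/q<\rho_q(w)\le9/q$. For any $w\in\Z_q^n$ and $b\in\Z_q$, define
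\[
F(w,b)=q\Pr(R\cdot w\equiv b\bmod q)-q_0\Pr(R\cdot w\equiv b\bmod q_0)
=\sum_{a\in H}\E_R\,e\Big(\frac{a(R\cdot w-b)}q\Big).
\]
By \eqref{low}, each $w\in\mathcal B_q$ has $F(w,b)>1$ for some $b$. If $w$ is uniform on all of $\Z_q^n$, orthogonality of characters gives
\[
\E_wF(w,b)^k=\sum_{\xi\in H^k}e\Big(-\frac bq\sum_i\xi_i\Big)\Pr(\xi X=0)\le\E Y.
\]
Since $F$ is real and $k$ is even, $|\mathcal B_q|\le q^{n+1}\E Y$. So the probability that some $w\in\mathcal B_q$ satisfies $R_1\cdot w\equiv\dots\equiv R_{n-r}\cdot w\pmod q$ is at most
\[
q^{n+1}(9/q)^{n-r-1}\,\E Y\le9^n2^{(r+2)n}\,\E Y.
\]
This remains negligible after summing over the at most $n$ values of $q$.

Suppose that none of these events occurs, and let $w$ be as in the proposition. If $\rho_q(w)>3/q$ for some power $q\le q_*$ of $3$, take the least such $q$. Then $q>q_0$ by \eqref{low}, and $\rho_q(w)\le\rho_{q/3}(w)\le9/q$ by minimality. Thus $w\bmod q$ lies in $\mathcal B_q$, a contradiction. For the largest power $q\le q_*$ of $3$, we conclude that $\rho_q(w)\le3/q\le9/q_*$.
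\end{proof}

\section{Proof of the moment bound}\label{secmoment}

We will expose part of $X$, count the remaining candidates for $\xi$ by (T3), and test each candidate on the unexposed block. The test uses the following estimate.

\begin{lemma}\label{block}
Fix $\gamma>0$, and let $k/2\le m\le k$ and $\gamma n\le n'\le n$. Let $B$ be an $m\times n'$ zero-one matrix with independent rows, the $i$th being uniform of weight $p_in'\le d$, where $p/2\le p_i\le3/4$. Then $\Pr(\xi B=v)\le d^{-\gamma n/6}$ for all $\xi\in H^m$ and $v\in\Z_q^{n'}$.
\end{lemma}

\begin{proof}
By (T2), at the cost of a factor $d^k$ we may take all entries independent, with mean $p_i$ in row $i$. Since $p_i(1-p_i)\ge p/8$,
\[
|1-p_i+p_ie(x)|^2=1-4p_i(1-p_i)\sin^2(\pi x)\le e^{-2p\|x\|^2}.
\]
Each $\xi_i$ has additive order greater than $q_0$. By Fourier inversion and H\"older's inequality, a given column satisfies its equation with probability at most
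\[
\frac1q\sum_{a\in\Z_q}\prod_{i=1}^me^{-p\|a\xi_i/q\|^2}
\le\max_i\frac1q\sum_{a\in\Z_q}e^{-pm\|a\xi_i/q\|^2}
\le\frac1{q_0}+\int_{\mathbb R}e^{-pmx^2}\,dx\le d^{-1/5}.
\]
Here we used $pm=\Omega(d/\sqrt{\log d})$. The resulting bound is $d^{k-\gamma n/5}\le d^{-\gamma n/6}$.
\end{proof}

\subsection*{Proof of Lemma~\ref{moment} in case (A)}

Put $L=e^{K+\eps}$, $\gamma=\eps/(4L)$ and $n'=\lceil\gamma n\rceil$. Let $J$ consist of the first $n-n'$ columns. A subspace $V\le\F_3^J$ of dimension at most $k$ projects injectively onto some set of at most $k$ coordinates (as in Odlyzko's argument \cite{Od}). So a vector of $\Omega$ whose restriction to $J$ lies in $V$ is determined by its entries on a fixed set of at most $k+n'\le2\gamma n$ coordinates. With $x=\min(1,Lp)$, the number of such vectors is at most
\[
\sum_{i\le d}\binom{k+n'}i\le x^{-d}(1+x)^{2\gamma n}\le\max(1,L^{-d}N)\,e^{\eps d/2},
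\]
where we used $p^{-d}\le N$. Therefore
\begin{equation}\label{subspace}
\Pr(R|_J\in V)\le e^{-\eps d/2}/q_*.
\end{equation}

Call a row atypical if its weight outside $J$ is not in $[pn'/2,3pn'/2]$. By the hypergeometric Chernoff bound \cite[Theorem 2.10]{JLR}, this has probability at most $2e^{-pn'/12}\le2/\tau$, where $\tau=e^{\gamma d/12}\le e^{\eps d/2}$. Let $M$ be the number of atypical rows of $X$.

Expose the rows in order. By \eqref{subspace}, each row contributes to $q^{\nu(X^J)}\tau^M$ a factor with conditional mean at most $1+q\tau e^{-\eps d/2}/q_*+2\le4$. Hence
\[
\E\big[q^{\nu(X^J)}\tau^M\big]\le4^k.
\]
Given $X^J$, there are at most $q^{\nu(X^J)}$ candidates for $\xi$. If $M\le k/2$, condition also on the atypical rows, and apply Lemma~\ref{block} to the remaining block for each candidate. If $M>k/2$, use $1\le\tau^{M-k/2}$. We obtain
\[
\E Y\le4^k\big(d^{-\gamma n/6}+\tau^{-k/2}\big).
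\]
This is negligible because $d\to\infty$ and $kd/n\to\infty$.\qed

\subsection*{Proof of Lemma~\ref{moment} in case (B)}

Here $k\sim n/\sqrt{\log n}$. Put $t_0=(\log n)^{2/3}$. In this proof, ranks and spans are over $\F_3$. For a zero-one matrix $B$ with $h\le k$ rows and $n$ columns, let
\[
\mathcal A(B)=\{a\in\F_3^h:aB\in\{0,1\}^n\}.
\]
Let $\sigma(B)$ be the largest $t\ge0$ for which some $t\times h$ matrix with all rows in $\mathcal A(B)$ has two invertible $t\times t$ submatrices on disjoint sets of columns.

\medskip\noindent\textbf{Claim 1.} \emph{There is a subspace $U\le\F_3^h$ of dimension at most $3\sigma(B)$ such that every $a\in\mathcal A(B)$ differs from some vector of $U$ in at most one coordinate. In particular, the row space of $B$ contains at most $27^{\sigma(B)}(2k+1)\le27^{\sigma(B)}n$ vectors of $\Omega$.}

\smallskip
Take a matrix $A$ attaining $\sigma(B)$, with the two column sets $C_1,C_2$. Let $U$ be spanned by the rows of $A$ and the coordinate vectors indexed by $C_1\cup C_2$. Suppose that $a\in\mathcal A(B)$ violates the claim. For $i=1,2$, subtract from $a$ a combination of the rows of $A$ to get a vector $a^{(i)}$ vanishing on $C_i$. Each $a^{(i)}$ has at least two nonzero coordinates outside $C_1\cup C_2$. So there are distinct $j_1,j_2\notin C_1\cup C_2$ with $a^{(i)}_{j_i}\ne0$. After appending the row $a$ to $A$, the submatrices on $C_1\cup\{j_1\}$ and $C_2\cup\{j_2\}$ are both invertible. This contradicts maximality.

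\medskip\noindent\textbf{Claim 2.} \emph{Let $B$ have $h\le k$ independent rows uniform on $\Omega$, and put $\pi_{h,t}=\Pr(\sigma(B)=t)$. Then $\pi_{h,t}\le e^{-tn/20}$ for all $t\ge t_0$.}

\smallskip
Fix a $t\times h$ matrix $A$ with invertible submatrices $A_1,A_2$ on disjoint column sets. Let $\beta$ have $h$ independent Bernoulli$(p)$ entries, and let $\zeta$ be independent of $\beta$ and uniform on $\{0,1\}^t$. Write $g(v)=3^{-|\supp v|/2}$. By Fourier inversion, (T5) and H\"older's inequality,
\begin{align*}
\Pr(A\beta\in\{0,1\}^t)=2^t\Pr(A\beta=\zeta)
&\le(2/3)^t\sum_{v\in\F_3^t}g(vA_1)g(vA_2)g(v)\\
&\le(2/3)^t\sum_{v\in\F_3^t}g(v)^3=(2\theta)^t.
\end{align*}
All rows of $A$ lie in $\mathcal A(B)$ exactly when $A$ maps every column of $B$ into $\{0,1\}^t$. By (T2) and a union bound over $A$, we get $\pi_{h,t}\le d^k3^{kt}(2\theta)^{tn}$. The claim follows, since $k=o(n)$, $k\log d=o(t_0n)$ and $\log(2\theta)<-0.07$.

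\medskip
Let $I$ index the lexicographically first row basis of $X$. Write $\nu=\nu(X)=k-|I|$ and $\sigma=\sigma(X_I)$. Sum over the possible sets $I$, expose the rows in $I$ first, and apply Claim~1 to each other row. Since $qn/N\le n^{-\eps}$, this gives
\[
q^s\Pr(\nu=s,\ \sigma=t)\le\binom ks\pi_{k-s,t}\,(27^tn^{-\eps})^s.
\]
Using Claim~2 and $27^{t_0}\le n^{\eps/2}$, we deduce
\[
\E[q^\nu;\,\sigma\ge t_0]\le2^k\sum_{t\ge t_0}27^{tk}e^{-tn/20},
\qquad
q^s\Pr(\nu=s,\ \sigma<t_0)\le\binom ksn^{-\eps s/2}.
\]
The first bound is negligible. The sum of the second over $s>k/4$ is at most $2^kn^{-\eps k/8}$, which is also negligible. Together the bounds also give $\E q^\nu\le2^{k+1}$. As $Y\le q^\nu$, it remains to bound $\E[Y;\mathcal G]$, where $\mathcal G=\{\sigma<t_0,\ \nu\le k/4\}$.

Suppose that $\mathcal G$ holds, and apply Claim~1 to $X_I$. Each of the $\nu$ rows outside $I$ is a vector of the space $UX_I$ plus a multiple of one row in $I$. Let $T$ consist of the rows outside $I$ and the at most $\nu$ rows of $I$ so used. Then $|T|\le k/2$ and $\rank X_T\le|T|-\nu+3t_0$. Let $J$ be a set of $k$ columns containing a column basis of $X$. Then $\nu(X^J)=\nu$, so
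\begin{equation}\label{TJ}
\nu(X^J)\le\nu(X_T)+3t_0.
\end{equation}

We now sum over deterministic sets $T,J$ with $|T|\le k/2$ and $|J|=k$. There are at most $4^n$ choices. Fix one, and condition on $X_T$ and $X^J$. This determines whether \eqref{TJ} holds. If it does, there are at most $q^{\nu(X_T)+3t_0}$ candidates for $\xi$. The unexposed block has at least $k/2$ independent rows of length $n-k$, each uniform of some weight in $[d-k,d]$. So Lemma~\ref{block} applies with $\gamma=1/2$. Since $\nu(X_T)\le\nu$ and $q\le2^n$,
\[
\E[Y;\mathcal G]\le4^n\,q^{3t_0}\,2^{k+1}\,d^{-n/12}\le\exp\big(-(\tfrac1{12}-o(1))\,n\log n\big).
\]
This is negligible, which completes the proof of Lemma~\ref{moment}.\qed

\section{Reduction of the theorems}\label{reduction}

\paragraph{The probability of $\cT_r$.}
Write $(x)_j$ for the falling factorial. For fixed $j$,
\begin{equation}\label{zmoments}
\E(z)_j=(n)_j\prod_{i=0}^{j-1}\Big(1-p-\frac{ip}{n-i}\Big)^n=(1+o(1))\,\mu^je^{-\binom j2\frac p{1-p}}.
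\end{equation}
Also $\mu\le ne^{-d}$, with asymptotic equality if $d=O(\log n)$. Passing to a subsequence, we may assume that $d-\log n$ has a limit in $[-\infty,\infty]$.

If the limit is $-\infty$, then $\mu\to\infty$ and $p\to0$. Chebyshev's inequality and \eqref{zmoments} give $\Pr(z\ge r)\to1$, so Theorem~\ref{main} holds. If the limit is $c\in\mathbb R$, then \eqref{zmoments} shows that $z$ converges in distribution to a Poisson variable of mean $e^{-c}$.

If the limit is $+\infty$, then $\mu,\lambda\to0$. Bonferroni's inequalities give $\Pr(z\ge r)\sim\E\binom zr$. If $Q$ has at most $n-r$ distinct rows, then some $r$ pairs of equal rows form a forest, which has probability at most $\lambda^r/r!$. The probability that the equal pairs form a matching of size exactly $r$ is
\[
\frac{(n)_{2r}}{2^rr!}\cdot\frac{(N)_{n-r}}{N^n}\sim\frac{\lambda^r}{r!}.
\]
Finally, given that $r$ specified columns vanish, two rows are equal with probability at most $\binom n2/\binom{n-r}d=o(1)$. So the two parts of $\cT_r$ intersect with probability $o(\E\binom zr)$. Hence $\Pr(\cT_r)$ is given by the right side of \eqref{explicit}.

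To prove Theorem~\ref{main}, it therefore remains to show that
\begin{equation}\label{goal}
\Pr(\corank Q\ge r\text{ and }\cT_r\text{ fails})=o\big((\mu+\lambda)^r\big)\qquad\text{when }d\ge\log n-O(1).
\end{equation}
For Theorem~\ref{window}, only the first assertion remains. From now on $d\to\infty$.

\paragraph{A dichotomy.}
Since $Q\one=d\one$, we have
\[
\mathcal L:=\{w\in\Z^n:Qw\in\Z\one\}=(\ker Q\oplus\mathbb Q\one)\cap\Z^n.
\]
Let $\cU$ be the event that $\mathcal L$ contains a $\delta$-spread vector, where $\delta>0$ is a small constant chosen later. Call a set of $r$ rows \emph{removable} if each of them lies in the rational span of the other $n-r$ rows. Let $D$ be the number of removable sets. If $\corank Q\ge r$, then $D\ge1$.

\begin{lemma}\label{average}
For every fixed $\delta$ and admissible $q_*$, we have $\E[D;\cU]\le(10n/q_*)^r$.
\end{lemma}

\begin{proof}
We bound the probability that $\cU$ holds and the last $r$ rows are removable. Expose the first $n-r$ rows. For $\cU$ to hold, there must be a $\delta$-spread $w\in\Z^n$ and an integer $b$ with $R_i\cdot w=b$ for all $i\le n-r$. Fix such a pair, depending only on the exposed rows. These rows are orthogonal to $dw-b\one$. If the last $r$ rows are removable, they are also orthogonal to this vector, so each satisfies $R_i\cdot w=b$. By Proposition~\ref{key}, the probability in question is at most $(9/q_*)^r$ plus a negligible term. As $q_*\le2^n$, this is at most $(10/q_*)^r$. Now sum over all sets of $r$ rows.
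\end{proof}

\begin{lemma}\label{dichotomy}
Suppose that $\cU$ fails and $\corank Q\ge z+j$, where $j\ge1$. Then there is a $j$-dimensional subspace $C\le\F_3^n$ such that $Qu\in\F_3\one$ for all $u\in C$, and such that $\supp C$ has size at most $j\delta n$ and contains no index of a zero column.
\end{lemma}

\begin{proof}
By (T4), the reduction of $\mathcal L$ modulo $3$ has dimension at least $z+j+1$. It contains the space $W$ spanned by $\one$ and the coordinate vectors of the $z$ zero columns. Choose $j$ vectors in the reduction that are independent modulo $W$. None of them is $\delta$-spread. So after subtracting suitable elements of $W$, each has at most $\delta n$ nonzero coordinates and vanishes on the zero columns. Let $C$ be their span.
\end{proof}

Passing to a further subsequence, we may assume that $p\to p_0\in[0,1/2]$.

\section{The case $p_0=0$}

Fix $0<\kappa\le1/6$ and put $y=\sqrt n\,e^{-(1-3\kappa)d}$. Call a set $S$ of columns a \emph{stopping set} if it contains no zero column and no row has exactly one $1$ in $S$.

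\begin{lemma}\label{sparse}
Suppose that $p\to0$ and $y\to0$, and fix $r\ge j\ge1$.
\begin{itemize}
\item[(a)] The probability that there is a stopping set $S$ with $j<|S|\le\kappa/(2p)$ is $O(y^{j+1})$. The same holds given that a specified set of at most $r$ columns vanishes.
\item[(b)] If $\delta$ is small in terms of $\kappa$ and $r$, then the following holds with probability $1-e^{-\Omega(n)}$. Every $u\in\F_3^n$ with $|\supp u|\le r\delta n$ and $Qu\in\F_3\one$ satisfies $|\supp u|\le\kappa/(2rp)$ and $Qu=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) After the conditioning, the rows are independent and uniform of weight $d$ on the remaining columns, with density $p'\in[p,2p]$. Fix a set $S$ of $s\le\kappa/(2p)$ of these columns. Put $x=sp'\le\kappa$ and $\tau=\sqrt{\kappa/x}\ge1$, so that $\tau x\le\kappa$. The number $h$ of ones that a given row has in $S$ satisfies $\E h=x$ and $\E\binom h\ell\le x^\ell/\ell!$. Thus
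\[
\E[\tau^h;\,h\ne1]\le1-x+\frac{x^2}2+\sum_{\ell\ge2}\frac{(\tau x)^\ell}{\ell!}\le1-(1-2\kappa)x.
\]
The columns of a stopping set of size $s$ contain at least $s$ ones. By Markov's inequality, $S$ is therefore a stopping set with probability at most $\tau^{-s}e^{-(1-2\kappa)sd}$. The expected number of stopping sets of size $s$ is at most
\[
\left(\frac{en}s\sqrt{\frac{2sd}{\kappa n}}\;e^{-(1-2\kappa)d}\right)^s\le y^s.
\]
Summing over $s>j$ proves (a).

(b) Put $\kappa'=\kappa/(2r)$, $S=\supp u$ and $s=|S|$. If $Qu$ is a nonzero multiple of $\one$, then every row has a one in $S$. The probability that this happens for some $S$ with $sp\le\kappa'$ is at most $2^n(\kappa')^n\le3^{-n}$.

Now fix $u$ with $\kappa'/p<s\le r\delta n$. We may assume $s,d\le n/4$. In (T1), some pair meets $S$ with probability at least $1-(1-s/n)^d\ge1-e^{-\kappa'}$. Given the earlier pairs, the first such pair is uniform among the pairs meeting $S$ in a set of at least $2s$ coordinates containing $S$. So it has exactly one element in $S$ with probability at least $1/2$. In that case its coin changes $R\cdot u$. Hence
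\[
\max_b\Pr(R\cdot u=b)\le1-(1-e^{-\kappa'})/4\le e^{-\kappa'/8}.
\]
For small $\delta$, there are at most $e^{\kappa'n/16}$ choices of $(u,b)$. A union bound finishes the proof.
\end{proof}

Choose $\delta$ as in (b). Suppose that the event in (b) holds, and let $C$ be as in Lemma~\ref{dichotomy} with $j\le r$. Then $Qu=0$ for all $u\in C$. The set $S=\supp C$ is the union of the supports of $j$ basis vectors, so $|S|\le\kappa/(2p)$. It is a stopping set, because each of its elements lies in the support of some $u$ with $Qu=0$. Moreover $|S|>j$, since otherwise $C=\F_3^S$ and the columns in $S$ would vanish. So $S$ is one of the sets counted in (a).

Also $N\ge p^{-d}$ and $p\to0$, so $q_*=e^{2d}$ is admissible.

\begin{proof}[Proof of \eqref{goal} when $p_0=0$]
Take $\kappa=1/(6r+6)$. Then $y\to0$, since $d\ge\log n-O(1)$. As $\mu=ne^{-(1+o(1))d}$, for $1\le j\le r$ we have
\[
y^{j+1}\le n^je^{-(j+1/2)d}=o(\mu^j).
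\]
On $\cU$, use Lemma~\ref{average}. Otherwise apply Lemma~\ref{dichotomy} with $j=r-z\ge1$, and sum over the set of $r-j$ zero columns using \eqref{zmoments} and Lemma~\ref{sparse}. The probability in \eqref{goal} is at most
\[
(10ne^{-2d})^r+e^{-\Omega(n)}+\sum_{j=1}^rO(\mu^{r-j}y^{j+1})=o(\mu^r).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{window} when $p_0=0$]
Take $r=j=1$, and choose $\kappa$ with $(1-3\kappa)(\frac12+\eps)>\frac12$, so that $y\to0$. Always $\corank Q\ge z$. Lemmas~\ref{average}, \ref{dichotomy} and \ref{sparse} give
\[
\Pr(\corank Q>z)\le10ne^{-2d}+e^{-\Omega(n)}+O(y^2)=o(1).\qedhere
\]
\end{proof}

\section{The case $p_0>0$}

Put $\alpha=p^2+(1-p)^2$. We first note that
\begin{equation}\label{minor}
np^n=o(\lambda)\qquad\text{and}\qquad n^2\alpha^n=o(\mu+\lambda).
\end{equation}
The first estimate follows from $p^n\le2^{-n}\le1/N$. For the second, put $x=1-2p$, so that $\alpha=(1+x^2)/2$. If $x\le n^{-1/2}$, then $\alpha^n\le e\,2^{-n}=o(1/N)$. Otherwise $\alpha/(1-p)\le1-px$, and so $n^2\alpha^n\le ne^{-p\sqrt n}\mu=o(\mu)$.

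Let $\beta$ denote a vector of independent Bernoulli$(p)$ variables. Every atom of $\pm\beta_1\pm\beta_2$ in $\F_3$ has probability at most $\alpha$.

\begin{lemma}\label{three}
There is $c=c(p_0)>0$ with the following property. Let $A$ be a matrix over $\F_3$ with $r$ rows that contains an $r\times r$ identity submatrix and has a row with at least three nonzero entries. Then $\Pr(A\beta=b)\le(1-c)(1-p)^r$ for all $b\in\F_3^r$.
\end{lemma}

\begin{proof}
The equation given by that row holds with probability at most $\alpha$. If $p\ge1/3$, then by Fourier inversion and (T5) it also holds with probability at most $\theta<1/2$. Using the first bound when $p_0<1/2$ and the second when $p_0=1/2$, we get the bound $(1-c)(1-p)$. This equation involves none of the other $r-1$ identity coordinates. Given all remaining coordinates, the other equations prescribe the values of these $r-1$, which contributes a factor at most $(1-p)^{r-1}$.
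\end{proof}

We now prove \eqref{goal}. Assume that $\corank Q\ge r$ and that $\cT_r$ fails.

\paragraph{When $\cU$ fails.}
Apply Lemma~\ref{dichotomy} with $j=r-z$, and add to $C$ the coordinate vectors of the zero columns. Taking a basis in reduced row echelon form gives an $r\times n$ matrix $A$ over $\F_3$ of rank $r$, with at most $2r\delta n$ nonzero columns. There is a vector $b\in\F_3^r$ with $AR_i=b$ for all $i$. We take a union bound over $(A,b)$.

First suppose that some row of $A$ has at least three nonzero entries. Let $P$ consist of the $r$ pivot coordinates and two other coordinates in the support of that row. Condition on the entries of $R$ at the nonzero columns of $A$ outside $P$. The unexposed entries form a uniform vector of fixed weight, with density $p+O_r(\delta)$. So the law of $R|_P$ is within total variation distance $O_r(\delta)+o(1)$ of the product Bernoulli$(p)$ law. For small $\delta$, Lemma~\ref{three} gives
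\[
\Pr(AR=b)\le(1-c/2)(1-p)^r.
\]
The number of pairs $(A,b)$ is at most $3^r\sum_{s\le2r\delta n}\binom ns3^{rs}$, which is at most $e^{cn/4}$ for small $\delta$. Fix such a $\delta$. The total contribution of these pairs is at most $e^{-cn/4}(1-p)^{rn}=o(\mu^r)$.

Now suppose that every row of $A$ has at most two nonzero entries. Let $\ell\le r$ be the number of nonzero nonpivot columns. There are $O(n^{r+\ell})$ choices of $(A,b)$. For each nonzero nonpivot column, choose a row in which it is nonzero. These $\ell$ rows are distinct, and they have disjoint supports of size two that avoid the other $r-\ell$ pivots. Hence $\Pr(A\beta=b)\le\alpha^\ell(1-p)^{r-\ell}$. If $\ell=0$, then $b\ne0$ because $z<r$, and the bound improves to $p(1-p)^{r-1}$.

At most $2r$ coordinates are involved and $p_0>0$, so $\Pr(AR=b)\le(1+O(1/n))\Pr(A\beta=b)$. By \eqref{minor}, the total contribution is
\[
O(np^n\mu^{r-1})+\sum_{\ell=1}^rO\big((n^2\alpha^n)^\ell\mu^{r-\ell}\big)=o\big((\mu+\lambda)^r\big).
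\]

\paragraph{When $\cU$ holds and $p_0<1/2$.}
Stirling's formula gives $N(1-p)^n=((1-p_0)/p_0)^{d+o(d)}$. Use (A) with $K=1/p_0$ and $\eps<\log((1-p_0)/p_0)$. Then $q_*=Ne^{-\eps d}$ and $n/q_*=o(\mu)$. By Lemma~\ref{average}, the contribution is $o(\mu^r)$.

\paragraph{When $\cU$ holds and $p_0=1/2$.}
Let $S$ be the support of the rational left kernel of $Q$. For each $i\in S$ there is a row basis avoiding row $i$. As $\corank Q\ge r$, this row belongs to a removable set. Hence $D\ge|S|/r$. Use (B) with $\eps=1/(2r)$. By Lemma~\ref{average} and Markov's inequality, the case $|S|\ge n^{2/3}$ contributes at most
\[
rn^{-2/3}\big(10n^{2+1/(2r)}/N\big)^r=O(n^{-1/6}\lambda^r).
\]

If $|S|<n^{2/3}$, then (T4) gives an $r\times n$ matrix $A$ over $\F_3$ of rank $r$, in reduced row echelon form, with fewer than $n^{2/3}$ nonzero columns and with $AQ=0$. The rows of $Q$ are nonzero zero-one vectors. So a nontrivial relation modulo $3$ among at most two of them must say that two rows are equal. If every row of $A$ had at most two nonzero entries, each of the $r$ rows of $Q$ with a pivot index would equal a row with a nonpivot index, and $\cT_r$ would hold.

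Thus some row of $A$ has at least three nonzero entries. There are $e^{o(n)}$ choices of $A$. For each one, apply (T2) to the fewer than $n^{2/3}$ rows of $Q$ involved, and then Lemma~\ref{three} to each column. The contribution is at most
\[
e^{o(n)}\,d^{\,n^{2/3}}\big((1-c)(1-p)^r\big)^n=o(\mu^r).
\]

This proves \eqref{goal}, and hence Theorem~\ref{main}. In particular, when $p_0>0$ we have $\corank Q=z=0$ with probability $1-o(1)$, which completes the proof of Theorem~\ref{window}.\qed

\end{document}
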